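\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Perforated balls and high Steklov eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem of maximizing the $j$-th Steklov eigenvalue among bounded domains in $\R^n$, $n\geq 3$, with given boundary area. We prove that for all sufficiently large $j$ no smooth domain is a maximizer. We also identify the domains which come close to the supremum. As $j\to\infty$ they converge, after rescaling, to a single ball, and their boundary area becomes uniformly distributed over the solid ball. Both results rest on an asymptotically sharp inequality between the index of an eigenvalue, the volume and the boundary area.
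\end{abstract}

\maketitle

\section{Introduction}

This paper concerns shape optimization for Steklov eigenvalues of high index in dimension at least three. Let $0=\sigma_0<\sigma_1\leq\sigma_2\leq\cdots$ be the Steklov eigenvalues of a bounded domain $\Omega\subset\R^n$, and put
\[
 \bar\sigma_j(\Omega)=\sigma_j(\Omega)|\partial\Omega|^{\frac1{n-1}},\qquad
 \Sigma_j=\sup_\Omega\bar\sigma_j(\Omega).
\]
The supremum is the same over smooth and over Lipschitz domains. For simply connected plane domains the sharp bound is $\bar\sigma_j\leq2\pi j$ (\cite{Wein}, \cite{HPS}, \cite{GP1}). For arbitrary plane domains, Girouard, Karpukhin and Lagac\'e \cite{GKL} proved that $\Sigma_j=8\pi j$. This value can be approached by perforating any simply connected domain, so the planar problem does not select a shape.

For $n\geq3$, Colbois, El Soufi and Girouard \cite{CEG} showed that $\Sigma_j\leq C(n)j^{2/n}$. The ball maximizes $\bar\sigma_1$ among convex domains \cite{BFNT}, but not among contractible ones \cite{FS2}. Hong \cite{H} proved that surgeries of codimension at least two hardly change the spectrum, and deduced that $\Sigma_j$ is given neither by a ball nor by $j$ equal balls. Under a different normalization, which also involves the volume, Vinokurov \cite{Vin} recently found the sharp bounds for $j=1,2$ and $n\geq7$.

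Girouard and Polterovich \cite[Open Problem 2]{GP2} asked which domain, or which sequence of domains, realizes the supremum. The question is posed for every $j$ in \cite[Question 3.1]{H}. We answer it for large $j$.

\begin{theorem}\label{nonattain}
For every $n\geq3$ there is $j_0$ such that, for all $j\geq j_0$, every bounded smooth domain $\Omega\subset\R^n$ satisfies $\bar\sigma_j(\Omega)<\Sigma_j$.
\end{theorem}

Nevertheless, and in contrast to the planar case, there is an optimal shape.

\begin{theorem}\label{shape}
Let $n\geq3$, and let $\Omega_j\subset\R^n$ be bounded Lipschitz domains with $|\Omega_j|=|\B^n|$ and $\bar\sigma_j(\Omega_j)/\Sigma_j\to1$. Then, after translations,
\begin{enumerate}
\item $|\Omega_j\triangle\B^n|\to0$;
\item $|\partial\Omega_j|^{-1}\int_{\partial\Omega_j}f\to|\B^n|^{-1}\int_{\B^n}f$ for every bounded continuous function $f$ on $\R^n$;
\item $j^{-\frac{n-2}{n(n-1)}}|\partial\Omega_j|$ tends to a positive constant depending only on $n$.
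\end{enumerate}
\end{theorem}

Thus for a fixed large $j$, every maximizing sequence eventually stays close to one ball, with nearly all of its boundary spread evenly through the interior. Convergence of optimal shapes to the disc is known for Dirichlet eigenvalues of plane domains of given perimeter \cite{BF}. There the optimal sets are convex, whereas here their isoperimetric ratio tends to infinity.

Both theorems depend on the following result. Throughout the paper,
\[
 R=R_j=j^{\frac1{n-1}},\qquad M=M_j=R^{\,n-\frac2n}.
\]

\begin{theorem}\label{region}
Let $n\geq3$, let $a,b>0$ be the dimensional constants of Definition \ref{constants}, and let $v,m>0$. There are smooth domains $\Omega_j\subset\R^n$ with
\begin{equation}\label{limits}
 \sigma_j(\Omega_j)\geq1,\qquad \frac{|\Omega_j|}{R_j^n}\to v,\qquad \frac{|\partial\Omega_j|}{M_j}\to m
\end{equation}
if and only if
\[
 \Phi(v,m):=a\,v^{\frac{n-1}n}+b\,m^{\frac n2}v^{1-\frac n2}\leq1 .
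\]
Moreover, with $\tau=\frac{n(n-2)}{n^2-2}$,
\begin{equation}\label{asymptotics}
 \lim_{j\to\infty}j^{-\frac{n^2-2}{n(n-1)^2}}\,\Sigma_j
 =\Big(\frac{1-\tau}b\Big)^{\frac2{n(n-1)}}\Big(\frac\tau a\Big)^{\frac{n-2}{(n-1)^2}} .
\end{equation}
\end{theorem}

The two terms of $\Phi$ count two kinds of eigenfunctions. The first kind lives near the visible outer boundary, and its number is at least a constant times the area of that boundary. This is where the isoperimetric inequality enters. The second kind lives in the interior, where the rest of the boundary acts like a potential.

To prove Theorem \ref{nonattain} we compare the area of the boundary with its capacity. Equality in Theorem \ref{region} forces the ratio of capacity to area to tend to infinity. On the other hand, we show that the Euler--Lagrange equations of a smooth maximizer bound this ratio by $6n-8$.

The constants $a$ and $b$ are defined by variational problems in a cube. We give explicit upper bounds for them but do not compute them. The index $j_0$ is not effective, and Theorem \ref{nonattain} does not exclude maximizers with merely Lipschitz boundary.

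In Section \ref{counting} we collect estimates for local counting functions and define $a$ and $b$. Section \ref{lower} contains the inequality $\Phi\leq1$ and its equality case, and Section \ref{surgery} shows that it is sharp. The three theorems are proved in Section \ref{optimization}.

\section{Counting Steklov eigenvalues in cubes}\label{counting}

From now on $n\geq3$, and a domain is a bounded connected open set. The letters $C,c$ denote positive constants depending only on $n$, unless stated otherwise. We write $\omega_n=|\B^n|$, and $P(E)$ for the perimeter of $E$; see \cite{AFP} for sets of finite perimeter.

For a Lipschitz domain $\Omega$ and a bounded function $V\geq0$, let
\[
 \sigma_j(\Omega,V)=\inf_{E}\ \sup_{f\in E\setminus\{0\}}
 \frac{\int_\Omega|\nabla f|^2}{\int_{\partial\Omega}f^2+\int_\Omega Vf^2},
\]
where $E$ ranges over the $(j+1)$-dimensional subspaces of $H^1(\Omega)$. Then $\sigma_j(\Omega)=\sigma_j(\Omega,0)$.

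Every Lipschitz domain $\Omega$ is a limit of smooth domains $\Omega_i$ which satisfy a uniform cone condition, with $|\Omega_i\triangle\Omega|\to0$ and $|\partial\Omega_i|\to|\partial\Omega|$ (see \cite{Ver}). For such a sequence the boundary measures converge weakly, and each Steklov eigenvalue converges \cite{BGT}. We refer to this as \emph{smoothing}.

For an open set $U\subset\R^n$, let $N(\Omega;U)$ be the largest dimension of a space of Lipschitz functions with compact support in $U$ on which
\[
 Q_\Omega(f)=\int_\Omega|\nabla f|^2-\int_{\partial\Omega}f^2
\]
is negative definite. Then $N(\Omega):=N(\Omega;\R^n)$ is the number of Steklov eigenvalues below $1$. Hence $N(\Omega)\geq1$, and $\sigma_j(\Omega)\geq1$ if and only if $N(\Omega)\leq j$. For disjoint open sets $U_i\subset U$,
\begin{equation}\label{super}
 \sum_iN(\Omega;U_i)\leq N(\Omega;U).
\end{equation}

The \emph{$\ell$-grid} is the family of cubes $\ell(z+[0,1)^n)$, $z\in\mathbb Z^n$. If $q$ is a cube, $kq$ denotes the open concentric cube with $k$ times its side. We call $q$ \emph{stable} if $N(\Omega;5q)=0$. By \eqref{super}, each grid has at most $5^nN(\Omega)$ unstable cubes.

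The first lemma is a localized form of the bounds in \cite{GNY} and \cite{CEG}.

\begin{lemma}\label{gny}
Let $E\subset\R^n$ have finite volume, and let $\mu$ be a finite measure without atoms. Suppose that $\int_E|\nabla f|^2-\int f^2d\mu$ has index at most $N$ on compactly supported Lipschitz functions, where $N\geq1$. Then for every Lipschitz function $\zeta:\R^n\to[0,1]$,
\[
 \int\zeta^2d\mu\leq CN^{\frac2n}|E\cap\{\zeta>0\}|^{1-\frac2n}+C\int_E|\nabla\zeta|^2 .
\]
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{GNY}, there are $2N$ annuli $\{r_i\leq|x-x_i|<s_i\}$, each carrying a fraction at least $c/N$ of the measure $\zeta^2\mu$, whose doubles $\{r_i/2\leq|x-x_i|<2s_i\}$ are disjoint. Choose cutoff functions $0\leq f_i\leq1$, equal to $1$ on the annuli and supported in the doubles, with $\int|\nabla f_i|^n\leq C$. The form is nonnegative on at least $N$ of the functions $\zeta f_i$. Summing over these gives
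\[
 c\int\zeta^2d\mu\leq2\int_{E\cap\{\zeta>0\}}\sum_i|\nabla f_i|^2+2\int_E|\nabla\zeta|^2 .
\]
Since the supports are disjoint, H\"older's inequality completes the proof.
\end{proof}

Estimates similar to the next one underlie the isodiametric inequality of \cite{BBG}.

\begin{lemma}\label{density}
If $x\in\Omega$ and $N(\Omega;B_1(x))=0$, then $|\Omega\cap B_1(x)|\geq c$.
\end{lemma}

\begin{proof}
Let $y(r)=|\Omega\cap B_r(x)|$. For $r<s\leq1$, take a cutoff $\zeta$ equal to $1$ on $B_r(x)$ and supported in $B_s(x)$. The Sobolev inequality for the $BV$ function $\zeta^2\mathbf 1_\Omega$, together with $Q_\Omega(\zeta)\geq0$, gives
\[
 y(r)^{\frac{n-1}n}\leq C\int_\Omega|\nabla\zeta^2|+C\int_{\partial\Omega}\zeta^2\leq\frac{C\,y(s)}{(s-r)^2}.
\]
So $y_k=y(\frac12+2^{-k})$ satisfies $y_{k+1}\leq C^ky_k^{n/(n-1)}$ for $k\geq1$. If $y(1)$ were smaller than a suitable $c$, this would give $y(\frac12)=0$, which is false.
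\end{proof}

\begin{lemma}\label{coarse}
Let $N=N(\Omega)$. There is a bounded set $F$ with $P(F)\leq CN$ and $|\Omega\triangle F|\leq C|\partial\Omega|$. Moreover,
\begin{equation}\label{apriori}
 |\partial\Omega|\leq CN^{\frac2n}|\Omega|^{1-\frac2n},\qquad |\Omega|\leq CN^{\frac n{n-1}}.
\end{equation}
\end{lemma}

\begin{proof}
If $q$ is a stable cube of side $\ell$, testing $Q_\Omega$ with a cutoff gives $|\partial\Omega\cap3q|\leq C\ell^{n-2}$. By the Poincar\'e inequality for $\mathbf 1_\Omega$,
\[
 \min\{|3q\cap\Omega|,|3q\setminus\Omega|\}\leq C\ell^{n-1}<\ell^n/2,
\]
once $\ell=\ell(n)$ is fixed large enough. Let $F$ be the union of the cubes of this grid with $|q\cap\Omega|\geq|q|/2$. If two adjacent cubes lie on different sides of $\partial F$, both are unstable. Hence $P(F)\leq CN$. The Poincar\'e inequality in each cube gives $|\Omega\triangle F|\leq C|\partial\Omega|$.

The first bound in \eqref{apriori} is Lemma \ref{gny} with $\zeta=1$. The second follows from it and from $|\Omega|\leq CP(F)^{n/(n-1)}+C|\partial\Omega|$.
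\end{proof}

Let $K_L=(-L/2,L/2)^n$ and $\R^n_-=\{x_n<0\}$. For a bounded function $V\geq0$ on a cube $K$, let $\mathcal N(V;K)$ be the number of negative eigenvalues of $-\Delta-V$ on $K$ with Neumann conditions.

\begin{definition}\label{constants}
We set $a=n\omega_n^{1/n}\beta$, where
\[
 \beta=\lim_{\eps\to0}\ \inf\Big\{\frac{N(\Omega;K_L)}{L^{n-1}}:\ L\geq\frac1\eps,\ |(\Omega\triangle\R^n_-)\cap K_L|\leq\eps L^n\Big\}
\]
and $\Omega$ ranges over smooth domains. We also set
\[
 b=\inf\Big\{\mathcal N(V;K_1)\Big(\int_{K_1}V\Big)^{-n/2}:\ 0\leq V\in L^\infty(K_1),\ V\neq0\Big\}.
\]
\end{definition}

By scaling, on every cube $K$,
\begin{equation}\label{bscaled}
 \mathcal N(V;K)\geq b\Big(\int_KV\Big)^{\frac n2}|K|^{1-\frac n2}.
\end{equation}

A \emph{tangent cube} of the ball $B_r$ is a cube $\gamma(K_L)$, where $\gamma$ is a rigid motion with $\gamma(0)\in\partial B_r$ and $B_r\subset\gamma(\R^n_-)$. For fixed $L$ and $r\to\infty$, there are disjoint tangent cubes covering all of $\partial B_r$ except for an area $o(r^{n-1})$. To see this, use almost isometric charts and a lattice of spacing slightly larger than $L$.

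\begin{lemma}\label{positive}
We have $0<\beta\leq(2\pi)^{1-n}\omega_{n-1}$ and $0<b\leq(2\pi)^{-n}\omega_n$.
\end{lemma}

\begin{proof}
Lemma \ref{gny} gives $b>0$, and Weyl's law for large constant $V$ gives the upper bound for $b$. The upper bound for $\beta$ follows from $N(B_r)\sim(2\pi)^{1-n}\omega_{n-1}|\partial B_r|$ and \eqref{super} applied to tangent cubes.

Finally, let $\Omega$ and $L$ be as in Definition \ref{constants} with $\eps$ small, and use the grid of Lemma \ref{coarse}. Most vertical columns of cubes in $K_{L/2}$ contain a cube in $F$ and a cube outside $F$, and hence an unstable cube. So $N(\Omega;K_L)\geq cL^{n-1}$.
\end{proof}

\section{A sharp lower bound for the number of eigenvalues}\label{lower}

For a smooth domain $\Omega$, let $\phi$ solve
\begin{equation}\label{phi}
 \Delta\phi=\phi\ \text{ in }\Omega,\qquad\phi=1\ \text{ on }\partial\Omega .
\end{equation}
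Then $0<\phi\leq1$. With $\nu$ the outer unit normal, we define the capacity of the boundary by
\[
 \capa(\partial\Omega)=\int_\Omega\big(|\nabla\phi|^2+\phi^2\big)=\int_{\partial\Omega}\partial_\nu\phi .
\]
In this section we prove the following.

\begin{proposition}\label{lowerbound}
Suppose that smooth domains $\Omega_j$ satisfy \eqref{limits}, with $v,m>0$, along some sequence $j\to\infty$. Then $\Phi(v,m)\leq1$. If equality holds, then
\begin{equation}\label{capinfty}
 \capa(\partial\Omega_j)/|\partial\Omega_j|\to\infty .
\end{equation}
In that case, after translating and passing to a subsequence, the domains $R^{-1}\Omega_j$ converge in measure to a ball, and their normalized boundary measures converge weakly to the normalized Lebesgue measure of that ball.
\end{proposition}

We first replace the area measure $\mu=\mu_j$ of $\partial\Omega_j$ by a potential. Part (iii) below says that a boundary of small capacity acts like a potential of strictly larger mass.

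\begin{lemma}\label{potential}
In the setting of Proposition \ref{lowerbound}, for large $j$ there are $\ell=\ell_j\in[1,R^{1/(2n)}]$ and bounded functions $V=V_j\geq0$ with the following properties.
\begin{enumerate}
\item[(i)] Every cube $q$ of the $\ell$-grid satisfies $\int_qV\leq2\mu(q)$, and
\[
 \sum_q\Big(\mu(q)-\int_qV\Big)_+=o(M).
\]
\item[(ii)] Suppose that $\int(|\nabla g|^2-Vg^2)$ is negative definite on a $d$-dimensional space of functions in $H^1(\R^n)$ supported in a compact set $Z$. Then $N(\Omega_j;U)\geq d$ for every open set $U$ containing the closed $\ell$-neighbourhood of $Z$.
\item[(iii)] If $\capa(\partial\Omega_j)\leq\Lambda|\partial\Omega_j|$ for all $j$, where $\Lambda\geq1$, then $V$ can be chosen so that $\int V\geq(1+c/\Lambda)|\partial\Omega_j|-o(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We write $\Omega=\Omega_j$ and split the proof into three steps.

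\textbf{Step 1: Choice of the scale.}
Let $\lambda=2^k$ be the largest power of $2$ not exceeding $R^{1/(2n)}$. The $\lambda$-grid has at most $Cj$ unstable cubes. Apply Lemma \ref{gny} with a cutoff which equals $1$ on these cubes and vanishes at distance $\lambda$ from them. Their total $\mu$-measure is then at most $Cj\lambda^{n-2}$. This is $o(M)$, because $M=jR^{(n-2)/n}$.

Let $q'$ be a stable cube of the $\lambda$-grid. Stability, a cutoff and the Sobolev inequality give $\int_{q'}f^2d\mu\leq C\int_{\R^n}|\nabla f|^2$ for all $f\in C_c^\infty(\R^n)$. Hence $(\int_{q'}f\,d\mu)^2\leq C\mu(q')\int|\nabla f|^2$. By duality,
\[
 \int_{q'}\int_{q'}|x-y|^{2-n}\,d\mu(x)\,d\mu(y)\leq C\mu(q').
\]
The sum of $\ell^{2-n}$ over those $\ell\in\{1,2,4,\dots,2^k\}$ for which $x$ and $y$ lie in the same cube of the $\ell$-grid is at most $C|x-y|^{2-n}$. So for one of these values of $\ell$,
\[
 \sum_q\ell^{2-n}\mu(q)^2\leq CM/k,
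\]
where $q$ runs over the cubes of the $\ell$-grid contained in stable cubes $q'$. Fix this $\ell$ and put $\delta=k^{-1/2}$, so that $\delta\to0$. Call a cube of the $\ell$-grid \emph{light} if $\mu(q)\leq\delta\ell^{n-2}$. We have shown that the remaining cubes have total $\mu$-measure $o(M)$.

\textbf{Step 2: Construction of a corrector.}
If no bound on the capacity is assumed, put $\mathcal G=\emptyset$, $t=0$ and $p=0$. Otherwise let
\[
 \kappa=(|\nabla\phi|^2+\phi^2)\mathbf 1_\Omega\,dx,\qquad\Lambda'=2\cdot3^n\Lambda,\qquad t=\frac1{20\Lambda'},
\]
and let $\mathcal G$ be the family of light cubes with $\mu(q)>0$ and $\kappa(3q)\leq\Lambda'\mu(q)$. Since $\sum_q\kappa(3q)\leq3^n\Lambda|\partial\Omega|$, we have
\begin{equation}\label{half}
 \sum_{q\in\mathcal G}\mu(q)\geq\tfrac12|\partial\Omega|-o(M).
\end{equation}
Extend $\phi$ by $1$ outside $\Omega$ and define
\[
 p=t\,\big(1-\dist(\,\cdot\,,\textstyle\bigcup\mathcal G)\big)_+\,(2\phi-1)_+ .
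\]
Then $0\leq p\leq t$, and $\{p>0\}$ is covered by the cubes $3q$ with $q\in\mathcal G$. For each $q\in\mathcal G$ we have $p=t$ on $\partial\Omega\cap q$, and
\begin{equation}\label{pbounds}
 |\Omega\cap3q\cap\{p>0\}|\leq4\kappa(3q),\qquad\int_{\Omega\cap3q}|\nabla p|^2\leq5t^2\kappa(3q).
\end{equation}

\textbf{Step 3: The test functions.}
Let $g\in H^1(\R^n)$ have compact support. Let $\bar g(x)$ be the mean of $g$ on $B_\ell(x)$, let $g_q$ be its mean on $q$, and put $D_q=\int_{5q}|\nabla g|^2$. Then $\int|\nabla\bar g|^2\leq\int|\nabla g|^2$, and on $3q$,
\begin{equation}\label{slow}
 |\nabla\bar g|^2\leq C\ell^{-n}D_q,\qquad|\bar g-g_q|^2\leq C\ell^{2-n}D_q .
\end{equation}
Consider the Lipschitz function $f=(1+p)\bar g$. The errors $o(1)$ below do not depend on $g$.

We have $\nabla f=\nabla\bar g$ almost everywhere on $\{p=0\}$, and $|\nabla f|^2\leq8|\nabla\bar g|^2+2\bar g^2|\nabla p|^2$ elsewhere. For $q\in\mathcal G$, \eqref{pbounds} and \eqref{slow} give
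\[
 \int_{\Omega\cap3q\cap\{p>0\}}|\nabla f|^2\leq20t^2\Lambda'\mu(q)g_q^2+C\Lambda'\delta D_q .
\]
Therefore
\[
 \int_\Omega|\nabla f|^2\leq(1+o(1))\int|\nabla g|^2+t\sum_{q\in\mathcal G}\mu(q)g_q^2 .
\]
Put $t_q=t$ if $q\in\mathcal G$, and $t_q=0$ otherwise. If $q$ is light, \eqref{slow} and the Poincar\'e inequality give
\begin{align*}
 \int_qf^2d\mu&\geq(1+2t_q)(1-\sqrt\delta)\mu(q)g_q^2-C\sqrt\delta\,D_q,\\
 \mu(q)g_q^2&\geq\frac{\mu(q)}{|q|}\int_qg^2-C\delta D_q .
\end{align*}
Hence there are positive numbers $\eps_j\to0$ such that
\[
 Q_\Omega(f)\leq(1+\eps_j)\int\big(|\nabla g|^2-Vg^2\big),\qquad
 V=\sum_{q\text{ light}}\frac{1+t_q-3\sqrt\delta}{1+\eps_j}\,\frac{\mu(q)}{|q|}\mathbf 1_q .
\]
The map $g\mapsto f$ is linear and enlarges supports by at most $\ell$, so (ii) follows. Step 1 gives (i), and together with \eqref{half} it gives (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{lowerbound}]
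If \eqref{capinfty} fails, pass to a subsequence on which the ratio is bounded, and choose $V_j$ as in Lemma \ref{potential}(iii). Otherwise use only (i) and (ii). Let $E_j=R^{-1}\Omega_j$, and let $\theta_j$ be the image of $M^{-1}V_j\,dx$ under $x\mapsto x/R$. Along a subsequence,
\begin{equation}\label{mprime}
 \theta_j(\R^n)\to m'\geq m,\qquad\text{and }m'>m\text{ if \eqref{capinfty} fails.}
\end{equation}

By Lemma \ref{coarse} and $M=o(R^n)$, there are sets $F_j$ of bounded perimeter with $|E_j\triangle F_j|\to0$. We apply the usual concentration-compactness argument. The Sobolev inequality in the cubes of the unit grid bounds $\sum_q|F_j\cap q|^{(n-1)/n}$ independently of $j$. So if the cubes are ordered by decreasing $|F_j\cap q|$, those after the $k$-th contain a volume $O(k^{-1/n})$ of $F_j$. Pass to a subsequence along which the distance between the $k$-th and the $l$-th cube has a limit in $[0,\infty]$ for all $k,l$, and group the cubes at bounded distance.

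After a further extraction, we obtain at most countably many sequences $x_j^\alpha$, with mutual distances tending to infinity, and sets $E^\alpha$ of finite perimeter, such that
\[
 E_j-x_j^\alpha\to E^\alpha\ \text{ locally in measure},\qquad\sum_\alpha|E^\alpha|=v .
\]
We may assume that the translates of $\theta_j$ by $-x_j^\alpha$ converge, against compactly supported continuous functions, to measures $\theta^\alpha$.

\begin{claim}\label{noloss}
Each $\theta^\alpha$ has a density $\rho_\alpha$ which vanishes outside $E^\alpha$, and $\sum_\alpha\int\rho_\alpha=m'$.
\end{claim}

\begin{proof}
Let $\zeta_j:\R^n\to[0,1]$ have bounded Lipschitz constants. We have $j^{2/n}R^{n-2}=M$, $R^{n-2}=o(M)$ and $\ell=o(R)$. So Lemmas \ref{potential}(i) and \ref{gny} give
\[
 \int\zeta_j^2\,d\theta_j\leq C|E_j\cap\{\zeta_j>0\}|^{1-\frac2n}+o(1).
\]
Taking translates of a fixed cutoff, we get $\theta^\alpha(U)\leq C|E^\alpha\cap U|^{1-2/n}$ for all open $U$. This proves the first assertion. For the second, let $\zeta_j$ vanish on $\bigcup_{\alpha\leq k}B_r(x_j^\alpha)$ and equal $1$ outside $\bigcup_{\alpha\leq k}B_{r+1}(x_j^\alpha)$. Then let $j$, $r$ and $k$ tend to infinity, in this order.
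\end{proof}

The next claim uses the blow-up method of Fonseca and M\"uller \cite{FM}.

\begin{claim}\label{twoterms}
We have $\displaystyle\sum_\alpha\Big(\beta P(E^\alpha)+b\int\rho_\alpha^{n/2}\Big)\leq1$.
\end{claim}

\begin{proof}
For an open cube $K$, of any orientation, put
\[
 n_\alpha(K)=\liminf_j\,j^{-1}N\big(\Omega_j;R(K+x_j^\alpha)\big).
\]
Choose finitely many indices $\alpha$, and for each a finite family of disjoint cubes. By \eqref{super}, the sum of the corresponding numbers $n_\alpha(K)$ is at most $1$. It therefore suffices to fix $\alpha$ and find disjoint cubes for which $\sum n_\alpha(K)$ exceeds any given number less than $\beta P(E^\alpha)+b\int\rho_\alpha^{n/2}$. We may assume that $x_j^\alpha=0$.

We first show that for every cube $K$,
\begin{equation}\label{bulk}
 n_\alpha(K)\geq b\Big(\int_K\rho_\alpha\Big)^{\frac n2}|K|^{1-\frac n2}.
\end{equation}
Let $K'\Subset K$ be a smaller cube, and let $\zeta\in C_c^\infty(K)$ satisfy $0\leq\zeta\leq1$, with $\zeta=1$ on $K'$. The potential $W_j(x)=R^2V_j(Rx)\mathbf 1_{K'}(x)$ has integral $j^{2/n}\theta_j(K')$. Given $\eps>0$, there is $d$ independent of $j$ such that
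\[
 \int_K|\nabla(\zeta g)|^2\leq(1+\eps)\int_K|\nabla g|^2
\]
whenever $g$ is orthogonal to the first $d$ Neumann eigenfunctions of $K$. If such a $g$ is negative for the Neumann form with potential $W_j/(1+\eps)$, then $(\zeta g)(\cdot/R)$ is negative for the form with potential $V_j$. By Lemma \ref{potential}(ii), for large $j$,
\[
 N(\Omega_j;RK)\geq\mathcal N\big(W_j/(1+\eps);K\big)-d .
\]
Now use \eqref{bscaled}, let $j\to\infty$, and then let $\eps\to0$ and $K'\uparrow K$. This proves \eqref{bulk}.

Next fix $\eps>0$. For $x$ in the reduced boundary of $E^\alpha$, let $K(x,r)$ be a cube of side $r$, centred at $x$, with a face orthogonal to the normal at $x$. The blow-up of $E^\alpha$ at $x$ is a half-space. Since $R^{n-1}=j$, the definition of $\beta$ gives
\[
 n_\alpha(K(x,r))\geq(\beta-\eps)r^{n-1}
\]
for all small $r$. Also, the perimeter of $E^\alpha$ in $\overline{K(x,r)}$ is $(1+o(1))r^{n-1}$. By the Morse covering theorem \cite[Theorem 5.51]{AFP}, we can choose finitely many such cubes, with disjoint closures and sides $r_i\leq\eps$, so that
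\[
 P(E^\alpha)-\eps\leq\sum r_i^{n-1}\leq2P(E^\alpha).
\]
The union $Z_\eps$ of their closures has volume at most $2\eps P(E^\alpha)$.

Add to this family many small grid cubes disjoint from $Z_\eps$. By \eqref{bulk}, Lebesgue differentiation and Fatou's lemma, their contribution can be made to exceed any number less than $b\int_{\R^n\setminus Z_\eps}\rho_\alpha^{n/2}$. Letting $\eps\to0$ proves the claim.
\end{proof}

The isoperimetric inequality and H\"older's inequality now give
\begin{gather*}
 \sum_\alpha\beta P(E^\alpha)\geq a\sum_\alpha|E^\alpha|^{\frac{n-1}n}\geq a\,v^{\frac{n-1}n},\\
 \sum_\alpha\int_{E^\alpha}\rho_\alpha^{n/2}\geq(m')^{\frac n2}v^{1-\frac n2}.
\end{gather*}
Hence $\Phi(v,m)\leq\Phi(v,m')\leq1$.

Suppose that $\Phi(v,m)=1$. Then $m'=m$, so \eqref{capinfty} holds by \eqref{mprime}. All the inequalities just used are equalities. So exactly one $E^\alpha$ has positive volume, it is a ball of volume $v$, and $\rho_\alpha=m/v$ on it. No volume or mass is lost, so the local convergence is global. Finally, $m'=m$ and Lemma \ref{potential}(i) give $\sum_q|\mu_j(q)-\int_qV_j|=o(M)$. Thus the images of $M^{-1}\mu_j$ under $x\mapsto x/R$ have the same limit as $\theta_j$.
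\end{proof}

\section{Surgery on a large ball}\label{surgery}

We now construct domains which show that Proposition \ref{lowerbound} is sharp. The idea of realizing a potential by small holes is due to Girouard, Henrot and Lagac\'e \cite{GHL}; see also \cite{GL} and \cite{GKL}. We include a proof of the version that we need.

\begin{lemma}\label{perforation}
Let $G$ be a Lipschitz domain, and let $V\geq0$ be bounded with compact support in $G$. There are domains $G_h$, obtained by removing finitely many disjoint closed balls from $G$, such that $|\partial G_h|=|\partial G|+\int V$ and, as $h\to0$,
\[
 |G_h|\to|G|,\qquad\liminf\sigma_j(G_h)\geq\sigma_j(G,V)\quad\text{for every }j .
\]
\end{lemma}

\begin{proof}
From each cube $q$ of the $h$-grid with $\int_qV>0$, remove the concentric ball $B_q$ with $|\partial B_q|=\int_qV$. Its radius $r_q$ is $O(h^{n/(n-1)})$. Functions in $H^1(G_h)$ extend linearly across the holes, with Dirichlet energy increased at most by a factor $C$.

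Let $f\in H^1(G)$, and let $f_q$ be its mean on $q$. The trace inequality on $B_q$ and the Sobolev--Poincar\'e inequality on $q$ give
\[
 \int_{\partial B_q}(f-f_q)^2+\int_qV(f-f_q)^2\leq C\big(r_q+h^2\|V\|_\infty\big)\int_q|\nabla f|^2 .
\]
So the norms of $f$ in $L^2(\bigcup\partial B_q)$ and in $L^2(V\,dx)$ differ by at most $o(1)\|\nabla f\|_{L^2(G)}$.

Suppose that $\sigma_j(G_h)\to\sigma<\infty$ along a sequence. The extensions of the first $j+1$ orthonormal eigenfunctions of $G_h$ are bounded in $H^1(G)$. Their weak limits along a subsequence are orthonormal for $\int_{\partial G}f^2+\int Vf^2$. Since the volume of the holes tends to zero, $f_h\rightharpoonup f$ in $H^1(G)$ implies $\mathbf 1_{G_h}\nabla f_h\rightharpoonup\nabla f$ in $L^2$. Hence the Rayleigh quotient is at most $\sigma$ on the span of the limits.
\end{proof}

Next we graft copies of a nearly optimal cell from Definition \ref{constants} onto a sphere. Nothing is known about the shape of the cell, so the cuts must be sealed without creating many eigenvalues. Below, a \emph{condition} means the vanishing of one linear functional on the Lipschitz functions on $\R^n$.

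\begin{lemma}\label{graft}
For every small $\eps>0$ there is $D$ with the following property. For all large $r$ there is a Lipschitz open set $G$, with $B_{r-D}\subset G\subset B_{r+D}$ and $|\partial G|\leq Dr^{n-1}$, such that
\begin{equation}\label{layer}
 \int_{\partial G}f^2\leq(1+C\eps)\int_{G\setminus B_{r-D}}|\nabla f|^2
\end{equation}
for all $f$ satisfying a set of at most $(\beta+C\eps)|\partial B_r|$ conditions.
\end{lemma}

\begin{proof}
\textbf{Step 1: Inequalities on balls.}
Let $T\geq2$, and let $B$ be a ball of radius between $2T$ and $3T$. Orthogonality to the first $k_0=k_0(\eps)$ Neumann eigenfunctions of $B$ implies
\begin{equation}\label{ball1}
 \int_Bf^2\leq\eps^2T^2\int_B|\nabla f|^2,\qquad
 \int_Af^2\leq C|A|^{\frac1{n-1}}\int_B|\nabla f|^2
\end{equation}
for every measurable $A\subset\partial B$. The second inequality follows from H\"older's inequality and the scale invariant Sobolev trace inequality for functions of mean zero. Fix $T$ so that $k_0\leq\eps T^{n-1}$.

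By compactness of the trace, there is $k_1=k_1(\eps,T)$ such that $k_1$ conditions imply
\begin{equation}\label{ball2}
 \int_{\partial B}f^2\leq\eps\int_B|\nabla f|^2 .
\end{equation}
We may take $k_1$ so large that the same holds with $B$ replaced by $B_1(y)\cap B_r$, where $y\in\partial B_r$ and $r\geq2$. Indeed, these sets are uniformly bi-Lipschitz to the unit ball.

\textbf{Step 2: Choice of the cut.}
By Definition \ref{constants}, there is a sequence of pairs $(\Omega,L)$, with $L\to\infty$, such that
\[
 N(\Omega;K_L)=(\beta+o(1))L^{n-1},\qquad|(\Omega\triangle\R^n_-)\cap K_L|=o(L^n).
\]
We use De Giorgi's slicing argument. There are at least $c\eps L/T$ values $s\in[(1-\eps)L,L-8T]$ for which the open $4T$-neighbourhoods of $\partial K_s$ are disjoint. By \eqref{super}, one of these neighbourhoods $U$ satisfies
\begin{equation}\label{slice}
 N(\Omega;U)+|(\Omega\triangle\R^n_-)\cap U|=o(L^{n-1}).
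\end{equation}
Let $K=K_s$ be the corresponding cube, and let $\{x_i\}$ be a maximal $T$-separated subset of $\partial K$. It has at most $C(L/T)^{n-1}$ points, and the balls $B_{4T}(x_i)\subset U$ can be split into $C$ families of disjoint balls. We call the index $i$
\begin{itemize}
\item \emph{empty} if $B_{2T}(x_i)$ does not meet $\Omega\cup\R^n_-$;
\item \emph{full} if $B_{4T}(x_i)\subset\R^n_-$ and $|B_{4T}(x_i)\setminus\Omega|\leq\eps^{n-1}$;
\item \emph{exceptional} otherwise.
\end{itemize}

There are $o(L^{n-1})$ exceptional indices. Indeed, only $O(L^{n-2})$ of the balls $B_{4T}(x_i)$ meet $\partial\R^n_-$. An exceptional ball below this plane contains a volume at least $\eps^{n-1}$ of $\R^n_-\setminus\Omega$. An exceptional ball above it contains a unit ball centred in $\Omega$. By Lemma \ref{density}, it then either supports a function with $Q_\Omega<0$ or contains a volume $c$ of $\Omega\setminus\R^n_-$. So the assertion follows from \eqref{slice}.

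We now fix a pair $(\Omega,L)$ so far along the sequence that $k_1T\leq\eps L$ and
\begin{equation}\label{cellcount}
 N(\Omega;K_L)+k_0\,\#\{i\}+k_1\,\#\{i\text{ exceptional}\}\leq(\beta+C\eps)s^{n-1}.
\end{equation}

\textbf{Step 3: Construction of $G$.}
For large $r$, take disjoint tangent cubes $\gamma(K_{s+8T})$ covering $\partial B_r$ up to an area $o(r^{n-1})$. There are at most $|\partial B_r|/s^{n-1}$ of them. For each $\gamma$ and each nonempty index $i$, let $B_{\gamma,i}$ be an open ball centred at $\gamma(x_i)$ with radius in $(2T,3T)$. If $i$ is full, we require
\begin{equation}\label{smallcap}
 |\partial B_{\gamma,i}\setminus\gamma(\Omega)|\leq\eps^{n-1}.
\end{equation}
By the coarea formula this holds for a set of radii of positive measure. Let $Y$ be the union of all the balls $B_{\gamma,i}$, and define
\[
 G=\Big(B_r\setminus\bigcup_\gamma\gamma(\overline K)\Big)\ \cup\ \bigcup_\gamma\gamma(\Omega\cap K)\ \cup\ Y .
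\]

Let $S$ be the open $T$-neighbourhood of $\partial K$. It is covered by the balls $B_{2T}(x_i)$, so
\begin{equation}\label{sealed}
 \gamma\big((\Omega\cup\R^n_-)\cap S\big)\subset Y .
\end{equation}
Consequently $G$ coincides with $Y$ in $\gamma(S)$, with $\gamma(\Omega)\cup Y$ in $\gamma(K)$, and with $B_r\cup Y$ outside the cubes $\gamma(\overline K)$. Locally, therefore, $G$ is a finite union of smooth open sets. By Sard's theorem, for almost every choice of the radii their normals are linearly independent at every common boundary point. For such a choice $G$ is Lipschitz. The stated inclusions and the area bound hold for some $D\geq nL$ independent of $r$.

\textbf{Step 4: Proof of \eqref{layer}.}
The boundary of $G$ is covered by the sets $\gamma(\partial\Omega\cap K\setminus S)$, the spheres $\partial B_{\gamma,i}$, and the set $\Gamma$ of points of $\partial B_r$ at distance at least $T$ from all the cubes $\gamma(K)$. We impose \eqref{ball1} on every $B_{\gamma,i}$, and \eqref{ball2} on those with $i$ exceptional.

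Consider one cell, in coordinates where $\gamma$ is the identity, and put $\zeta=\min\{1,\dist(\cdot,\R^n\setminus K)/T\}$. We require $\zeta f$ to be $Q_\Omega$-orthogonal to a maximal negative subspace of functions supported in $K_L$. This amounts to $N(\Omega;K_L)$ conditions, and it implies $Q_\Omega(\zeta f)\geq0$. By \eqref{sealed} and \eqref{ball1},
\begin{align*}
 \int_{\partial\Omega\cap K\setminus S}f^2
 &\leq(1+\eps)\int_{\Omega\cap K}|\nabla f|^2+\frac2{\eps T^2}\int_{\Omega\cap S}f^2\\
 &\leq(1+\eps)\int_{\Omega\cap K}|\nabla f|^2+2\eps\sum_i\int_{B_{\gamma,i}}|\nabla f|^2 .
\end{align*}

If $i$ is full and $r$ is large, then $\overline{B_{\gamma,i}}\subset B_r$. The description of $G$ in Step 3 then shows that $\partial G\cap\partial B_{\gamma,i}$ does not meet $\gamma(\Omega)$. We use \eqref{smallcap} and \eqref{ball1} for full indices, and \eqref{ball2} for exceptional ones. In both cases
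\[
 \int_{\partial G\cap\partial B_{\gamma,i}}f^2\leq C\eps\int_{B_{\gamma,i}}|\nabla f|^2 .
\]

Finally, take a maximal $1$-separated set of points $y\in\Gamma$, and impose \eqref{ball2} on the sets $B_1(y)\cap B_r\subset G$. Their boundaries cover $\Gamma$. The number of points $y$ is at most $C|\partial B_r\setminus\bigcup\gamma(K)|\leq C(T/L)r^{n-1}$, so this takes at most $C\eps r^{n-1}$ conditions.

The sets $B_{\gamma,i}$ and $B_1(y)\cap B_r$ have overlap at most $C$, the sets $\gamma(\Omega\cap K)$ are disjoint, and all of them lie in $G\setminus B_{r-D}$. Adding the estimates gives \eqref{layer}. By \eqref{cellcount}, the total number of conditions is at most $(\beta+C\eps)|\partial B_r|$.
\end{proof}

\begin{proposition}\label{construction}
If $v,m>0$ and $\Phi(v,m)\leq1$, there are smooth domains $\Omega_j$ satisfying \eqref{limits}.
\end{proposition}

\begin{proof}
By a diagonal argument, we may assume that $\Phi(v,m)<1$. Fix a small $\eps>0$. Define $r$ by $|B_r|=vR^n$, and take $G$ from Lemma \ref{graft}. Then
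\[
 \beta|\partial B_r|=a\,v^{\frac{n-1}n}j,\qquad|G|\sim vR^n,\qquad|\partial G|=o(M).
\]
Choose a nonzero potential $W$ on $K_1$ with $\mathcal N(W;K_1)\leq(b+\eps)(\int W)^{n/2}$, and let
\[
 h^2=\frac vm\,R^{2/n}\int_{K_1}W .
\]
On each cube of the $h$-grid whose closure lies in $B_{r-D}$, let $V$ be a translate of $h^{-2}W(x/h)$. Put $V=0$ elsewhere. There are $(1+o(1))vR^nh^{-n}$ such cubes, so $\int V\sim mM$. Imposing $\mathcal N(W;K_1)$ conditions on each cube gives $\int Vf^2\leq\int_{B_{r-D}}|\nabla f|^2$. The number of these conditions is at most $(b+\eps)m^{n/2}v^{1-n/2}j$.

Together with those of Lemma \ref{graft}, we have at most $j$ conditions if $\eps$ is small. So the form
\[
 (1+C\eps)\int_G|\nabla f|^2-\int_{\partial G}f^2-\int_GVf^2
\]
has index at most $j$ on $H^1(G)$. The same is true on the component $G'$ of $G$ which contains $B_{r-D}$. Hence $\sigma_j(G',V)\geq(1+C\eps)^{-1}$.

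Lemma \ref{perforation} and smoothing now give, for all large $j$, smooth domains with $\sigma_j\geq1-C\eps$, volume $(v+o(1))R^n$ and boundary area $(m+o(1))M$. Dilate them by $1-C\eps$, and let $\eps\to0$ by a diagonal argument.
\end{proof}

\begin{remark}
The boundaries of these domains can be made connected by removing thin tubes around arcs which join their components. By \cite[Theorem 1.1]{H}, this changes $\bar\sigma_j$ by an arbitrarily small amount.
\end{remark}

\section{Shape optimization for high Steklov eigenvalues in $\R^n$}\label{optimization}

\begin{proof}[Proof of Theorem \ref{region}]
The equivalence follows from Propositions \ref{lowerbound} and \ref{construction}. By scaling, $\Sigma_j^{n-1}$ is the supremum of $|\partial\Omega|$ over smooth domains with $\sigma_j(\Omega)\geq1$. For such domains, \eqref{apriori} shows that the pairs $(|\Omega|/R^n,|\partial\Omega|/M)$ are bounded, and that a limit $(v,m)$ with $m>0$ has $v>0$. Therefore
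\[
 \Sigma_j^{n-1}/M_j\to m_*:=\sup\{m:\Phi(v,m)\leq1\text{ for some }v>0\}.
\]
With $s=av^{(n-1)/n}$, the inequality $\Phi\leq1$ reads
\[
 b\,m^{n/2}\leq(1-s)\,(s/a)^{\frac{n(n-2)}{2(n-1)}}.
\]
The right side has a unique maximum, at $s=\tau$. So $m_*$ is attained at exactly one point $(v_*,m_*)$, which satisfies $\Phi(v_*,m_*)=1$, and
\[
 v_*=\Big(\frac\tau a\Big)^{\frac n{n-1}},\qquad
 m_*=\Big(\frac{1-\tau}b\Big)^{\frac2n}\Big(\frac\tau a\Big)^{\frac{n-2}{n-1}}.
\]
This gives \eqref{asymptotics}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shape}]
By smoothing, we may assume that the domains are smooth. Rescale them so that $\sigma_j(\Omega_j)=1$. Then $|\partial\Omega_j|/M\to m_*$. By \eqref{apriori}, Proposition \ref{lowerbound} and the uniqueness of $v_*$, we also have $|\Omega_j|/R^n\to v_*$. The equality case of Proposition \ref{lowerbound} thus applies to every subsequence, which proves (1) and (2). Statement (3) follows from
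\[
 |\partial\Omega_j|\,|\Omega_j|^{-\frac{n-1}n}\sim m_*v_*^{-\frac{n-1}n}R^{1-\frac2n},
\]
since the left side is scale invariant.
\end{proof}

It remains to show that smooth maximizers cannot satisfy \eqref{capinfty}. The following estimate holds for every index.

\begin{proposition}\label{capbound}
Let $j\geq1$, and let $\Omega$ be a smooth domain with $\bar\sigma_j(\Omega)=\Sigma_j$ and $\sigma_j(\Omega)=1$. Then
\[
 \capa(\partial\Omega)\leq(6n-8)\,|\partial\Omega| .
\]
\end{proposition}

\begin{proof}
Let $A=|\partial\Omega|$. Let $H$ be the sum of the principal curvatures of $\partial\Omega$, taken positive for a ball.

\begin{claim}\label{euler}
There are Steklov eigenfunctions $u_1,\dots,u_k$ with eigenvalue $1$ such that $w=\sum u_i^2$ and $e=\sum|\nabla u_i|^2$ satisfy
\[
 w\geq1\ \text{ in }\Omega,\qquad(w-1)H=e-2w\ \text{ on }\partial\Omega,\qquad\int_{\partial\Omega}w=(n-1)A .
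\]
\end{claim}

\begin{proof}
We use the convexity argument which is standard for extremal eigenvalues; see for instance \cite{FS1}. Let $\psi\in C^\infty(\partial\Omega)$ and $0\leq V\in C_c^\infty(\Omega)$. Let $X$ be a smooth vector field which equals $\psi\nu$ on $\partial\Omega$ and vanishes on the support of $V$, and put $\Omega_t=(\mathrm{id}+tX)(\Omega)$. By Lemma \ref{perforation}, for small $t\geq0$,
\begin{equation}\label{maximal}
 \sigma_j(\Omega_t,tV)^{n-1}\Big(|\partial\Omega_t|+t\int V\Big)\leq\Sigma_j^{n-1}=A .
\end{equation}
Let $\mathcal E$ be the eigenspace for the eigenvalue $1$, with the norm of $L^2(\partial\Omega)$. By first order perturbation theory (see \cite{DKL} for the shape derivative), the derivatives at $t=0$ of the eigenvalues issuing from $1$ are the eigenvalues of the quadratic form
\[
 \dot Q(u)=\int_{\partial\Omega}\big(|\nabla u|^2-2u^2-Hu^2\big)\psi-\int_\Omega Vu^2
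\]
on $\mathcal E$. The derivative of $|\partial\Omega_t|$ is $\int_{\partial\Omega}H\psi$. So by \eqref{maximal}, for each pair $(\psi,V)$ there is $u\in\mathcal E$ with
\[
 \int_{\partial\Omega}u^2=(n-1)A,\qquad\dot Q(u)+\int_{\partial\Omega}H\psi+\int_\Omega V\leq0 .
\]
The last expression is linear in $(\psi,V)$, which ranges over a convex cone. It is affine in $u\otimes u$, which lies in the compact convex set of nonnegative symmetric tensors of trace $(n-1)A$. By the minimax theorem, a single tensor $\sum u_i\otimes u_i$ in this set works for all $(\psi,V)$. That is,
\[
 \int_{\partial\Omega}\big(e-2w-(w-1)H\big)\psi+\int_\Omega(1-w)V\leq0
\]
for all $\psi$ and all $V\geq0$. This proves the claim.
\end{proof}

Since the $u_i$ are harmonic and $\partial_\nu u_i=u_i$, we have
\begin{equation}\label{weq}
 \Delta w=2e,\qquad\partial_\nu w=2w,\qquad\Delta e\geq0,\qquad\int_\Omega e=(n-1)A .
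\end{equation}
Also $e\geq w\geq1$ on $\partial\Omega$.

Let $\phi$ be as in \eqref{phi} and put $\eta=|\nabla\phi|$. We use $\eta$ to eliminate the mean curvature, a device familiar from free boundary problems (compare \cite{CJK}). By the Hopf lemma, $\eta=\partial_\nu\phi>0$ on $\partial\Omega$, so $\eta$ is smooth near the boundary. Since $\phi$ is constant on $\partial\Omega$ and $\Delta\phi=1$ there,
\[
 \partial_\nu\eta=\partial_\nu^2\phi=1-H\eta .
\]
The function $\eta$ is Lipschitz, and it is subharmonic by Kato's inequality, because $\Delta\nabla\phi=\nabla\phi$. Using \eqref{weq}, then $w-1\geq0$, and then the boundary equation of Claim \ref{euler}, we obtain
\begin{align*}
 2\int_{\partial\Omega}w\eta-2\int_\Omega e\eta
 &=\int_\Omega\nabla(w-1)\cdot\nabla\eta
 \leq\int_{\partial\Omega}(w-1)(1-H\eta)\\
 &=(n-2)A-\int_{\partial\Omega}(e-2w)\eta .
\end{align*}
So $I=\int_{\partial\Omega}e\eta$ satisfies
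\begin{equation}\label{first}
 I\leq(n-2)A+2\int_\Omega e\eta .
\end{equation}

Next, the function $\chi=\frac12(\phi^2-1)$ is nonpositive, with $\Delta\chi\geq\eta^2$. On the boundary, $\chi=0$ and $\partial_\nu\chi=\eta$. Since $e$ is subharmonic,
\begin{equation}\label{second}
 \int_\Omega e\eta^2\leq\int_\Omega e\,\Delta\chi=I+\int_\Omega\chi\,\Delta e\leq I .
\end{equation}
Insert $2\eta\leq\frac12\eta^2+2$ in \eqref{first}, and use \eqref{second} and \eqref{weq}. This gives
\[
 I\leq(n-2)A+\tfrac12I+2(n-1)A .
\]
As $e\geq1$ on the boundary, $\capa(\partial\Omega)=\int_{\partial\Omega}\eta\leq I\leq(6n-8)A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonattain}]
Suppose that for infinitely many $j$ there is a smooth domain $\Omega_j$ with $\bar\sigma_j(\Omega_j)=\Sigma_j$. Rescale so that $\sigma_j(\Omega_j)=1$. As in the proof of Theorem \ref{shape}, these domains satisfy \eqref{limits} with $(v,m)=(v_*,m_*)$. Since $\Phi(v_*,m_*)=1$, Proposition \ref{lowerbound} gives $\capa(\partial\Omega_j)/|\partial\Omega_j|\to\infty$. This contradicts Proposition \ref{capbound}.
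\end{proof}

\end{document}
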